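\documentclass[twoside]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theoremmain}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\FF{\mathbb{F}}
\def\Aff{\mathbb{A}}
\def\WW{\mathcal{W}}
\def\XX{\mathcal{X}}
\def\OO{\mathcal{O}}
\def\cA{\mathcal{A}}
\def\cS{\mathcal{S}}
\def\pp{\mathfrak{p}}
\def\nn{\mathfrak{n}}
\def\lb{[\![}
\def\rb{]\!]}
\DeclareMathOperator{\GL}{GL}

\title[Eigenvarieties at the boundary of weight space]{Eigenvarieties for $\GL_2$ over number fields at the boundary of weight space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{eigenvariety, overconvergent cohomology, Bianchi modular forms}
\subjclass[2020]{11F85 (primary), 11F33, 11F75 (secondary)}

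\begin{document}

\begin{abstract}
We prove a halo theorem for $\GL_2$ over an arbitrary number field $F$: if $F_\pp=\QQ_p$, then near the boundary of weight space the eigenvariety breaks into open and closed pieces according to the slope at $\pp$. When $p$ splits completely, the pieces are finite over weight space, and every nonconstant family with fixed central character has arbitrarily small slopes at some prime above $p$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

Buzzard and Kilford \cite{BK} for $p=2$, and Roe \cite{Roe} for $p=3$, showed that the eigencurve of tame level one falls apart near the boundary of weight space. It becomes a union of annuli, on each of which the slope tends to zero with the valuation of the weight parameter. Liu, Wan and Xiao \cite{LWX} found a decomposition into finite pieces for all $p$, for definite quaternion algebras over $\QQ$. Ren and Zhao \cite{RZ} extended it to totally real fields in which $p$ splits completely.

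All of these proofs study the characteristic power series of an operator on a space containing many classical forms. Over a field with a complex place no such space is available. The eigenvariety is built from cohomology in several degrees, whose contributions to the characteristic power series are expected to cancel, and a family may have only finitely many classical points \cite{CaMa}. We show that the decomposition holds nonetheless.

Let $F$ be any number field, and let $D$ be a quaternion algebra over $F$, possibly $M_2(F)$, that is split above $p$. Let $\XX\to\WW$ be the eigenvariety of $D^\times$ of any tame level, made from overconvergent cohomology in all degrees \cite{Han}. For a prime $\pp$ with $F_\pp=\QQ_p$, write $w_\pp$ for the weight parameter at $\pp$ and $a_\pp$ for the eigenvalue of $U_\pp$. Normalize $v(p)=1$ and $|p|=1/p$. Put $e=p-1$ if $p$ is odd and $e=2$ if $p=2$, and let
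$$\mathcal I=\bigl\{\,\{0\},\ (0,1),\ \{1\},\ (1,2),\ \{2\},\ \ldots\,\bigr\}.$$

\begin{theoremmain}\label{thm-halo}
Suppose that $F_\pp=\QQ_p$. Over the region $1/p<|w_\pp|<1$, the eigenvariety is the disjoint union of open and closed subspaces $\XX_{\pp,I}$, for $I\in\mathcal I$, such that
$$\frac{v(a_\pp)}{e\,v(w_\pp)}\in I\quad\text{on }\XX_{\pp,I}.$$
If $p$ splits completely in $F$, then each intersection $\bigcap_{\pp\mid p}\XX_{\pp,I_\pp}$ is finite over the region of $\WW$ where $|w_\pp|>1/p$ for all $\pp\mid p$.
\end{theoremmain}

There is no hypothesis on $p$, on the level, on the cohomological degree or on the residual eigensystem, and no Galois representations are used. In the first assertion the other primes above $p$ may have any degree, and the weights at those primes are unrestricted.

\begin{theoremmain}\label{thm-family}
Suppose that $p$ splits completely in $F$. Let $Y\subseteq\XX$ be an irreducible closed subspace of positive dimension on which the central character of the weight is constant. Then there are $\pp\mid p$ and $I\in\mathcal I$ such that $Y\cap\XX_{\pp,I}$ contains a sequence of points with $|w_\pp|\to1$. Along this sequence $v(a_\pp)\to0$.
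\end{theoremmain}

Both theorems apply to Bianchi modular forms, including families with no classical points. They fall short of the exact formulas of \cite{BK,Roe}: on a piece indexed by an open interval we bound the slopes but do not compute them. We prove nothing about the slope at a prime with $F_\pp\ne\QQ_p$.

Section \ref{sec-prelim} sets up notation and states the results that we quote.

Section \ref{sec-chains} contains the main idea. The operator $U_\pp$ lifts to a finite complex of chains only up to homotopy, and a lift has many eigenvalues with no automorphic meaning. We write $U_\pp$ as a $\GL_2(\ZZ_p)$-equivariant operator followed by an Atkin--Lehner homotopy equivalence. Over the Iwasawa algebra the latter is homotopic to an isomorphism, and this gives a lift whose eigenvalues can all be controlled.

In Section \ref{sec-det} we compute the determinant of this lift on spaces of locally polynomial functions. The computation reduces to a finite Fourier transform, and it replaces the appeal to classical forms in earlier work.

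Section \ref{sec-matrix} removes the expected powers of $w_\pp$ from the matrix of the lift, and uses the determinant to show that what is left is nondegenerate modulo $p$. In Section \ref{sec-spectrum} we deduce that the spectrum has gaps, which proves Theorem \ref{thm-halo}.

Section \ref{sec-families} proves Theorem \ref{thm-family}, gives sharper statements in parallel weight, and shows that infinitely many pieces occur for Bianchi forms. Related results are discussed in Section \ref{sec-other}.

\subsection*{Acknowledgements}
The largest debt of this paper is to \cite{LWX}, which supplies both Lemma \ref{lwx-lemma} and the idea of testing its sharpness at characters of conductor $p^2$. The pattern of factoring out powers of the weight parameter and then examining a determinant over the residue field comes from \cite{BK,Roe}. Minimal complexes over Iwasawa algebras are used in Hida theory by Khare and Thorne \cite{KT}. Section \ref{sec-chains} is close in spirit to the way Pa\v sk\=unas \cite{Pas} equips injective representations of $\GL_2(\ZZ_p)$ with an Atkin--Lehner operator.

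\section{Preliminaries}\label{sec-prelim}

Set $q=p$ if $p$ is odd and $q=4$ if $p=2$, so that $e=q(1-1/p)$. Let $G=\mathrm{Res}_{F/\QQ}D^\times$. A weight is a pair $\kappa=(\kappa_1,\kappa_2)$ of continuous characters of $(\OO_F\otimes\ZZ_p)^\times$ whose central character $\kappa_1\kappa_2$ is trivial on the global units lying in the level. If $F_\pp=\QQ_p$, we regard $\exp(q)$ as a unit at $\pp$ and define
$$w_\pp=(\kappa_1/\kappa_2)(\exp q)-1 .$$
Fix such a prime $\pp$ until the end of Section \ref{sec-spectrum}. We abbreviate $T=w_\pp$ and $T'=\kappa_2(\exp q)-1$.

Inside $\GL_2(F_\pp)$, let $K=\GL_2(\ZZ_p)$, let $K(q)$ be its principal congruence subgroup of level $q$, and set
$$J=\Bigl\{\gamma\in K:\gamma\equiv\begin{pmatrix}1&*\\0&1\end{pmatrix}\bmod q\Bigr\},\qquad
\omega=\begin{pmatrix}0&1\\p&0\end{pmatrix},\qquad J'=\omega^{-1}J\omega .$$
Both $J$ and $J'$ are pro-$p$ subgroups of $K$ containing $K(q)$ with index $q$. They are equal when $p$ is odd. For $0\le b<p$ put
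$$u_b=\begin{pmatrix}1&b\\0&p\end{pmatrix},\qquad k_b=\begin{pmatrix}0&1\\1&b\end{pmatrix}\in K.$$
Then $u_b=\omega k_b$ and $Ju_0J=\bigsqcup_b Ju_b$. Let $H$ be the product of the pro-$p$ Iwahori subgroups at the other primes above $p$.

Let $\Omega$ be an affinoid in the region $|T|>1/p$ of $\WW$, and let $s$ be large in terms of $\Omega$. The Banach module of $s$-analytic functions of weight $\kappa\in\Omega$ is $\cA=A\mathbin{\hat\otimes}M$. Here $M$ comes from the primes other than $\pp$, and $A$ consists of the functions on $\ZZ_p$ that are analytic on every coset of $p^s\ZZ_p$. A matrix $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ in the monoid generated by $J$ and $u_0$ acts on $A$ on the left by
\begin{equation}\label{action}
(\gamma f)(z)=\kappa_2\bigl(\det\gamma\cdot|\det\gamma|\bigr)\,(\kappa_1/\kappa_2)(a+cz)\,f\Bigl(\frac{b+dz}{a+cz}\Bigr).
\end{equation}
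About $M$ we need only know that $H$ preserves its unit ball, and that an open normal subgroup of $H$, independent of $\kappa\in\Omega$, acts trivially on the unit ball modulo $p$.

\begin{proposition}[{Hansen \cite[Thm.~1.1.2, \S3.1, \S4]{Han}}]\label{hansen-prop}
The points of $\XX$ over $\kappa\in\Omega$ are the finite slope systems of Hecke eigenvalues in the cohomology of Iwahori level with coefficients in the continuous dual $\cA^*$. If $a_p$ is the eigenvalue of the compact operator $U_p$, then $(\kappa,a_p^{-1})$ is a finite morphism from $\XX$ to a Fredholm hypersurface in $\WW\times\Aff^1$.
\end{proposition}

The operators are normalized by \eqref{action}, so that $v(a_\pp)\ge0$. When $p$ splits completely, $a_p=\prod_{\pp\mid p}a_\pp$.

Our goal is to exclude certain numbers as eigenvalues of $U=U_\pp$, so we may make any change that enlarges the set of eigenvalues. We make three. First, we shrink the tame level $K^p$ until all arithmetic subgroups that occur are torsion-free. Second, we do not divide the locally symmetric space by the real points of the center. Up to homotopy this replaces it by a torus bundle over it, and an eigensystem survives in the Leray spectral sequence in the lowest degree where it occurs. Third, we pull back from Iwahori level to level $J\times H$. Pullback is injective, and it commutes with $U$ because the same representatives $u_b$ serve at both levels.

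Let $C_\infty$ be a maximal connected compact subgroup of $G(\RR)$. Give $G(\Aff_f)$ the discrete topology, and let $\cS$ be the complex of singular chains of
$$G(\QQ)\backslash\bigl(G(\RR)/C_\infty\times G(\Aff_f)/K^p\bigr).$$
It carries a right action of $G(\QQ_p)$. The group $K\times H$ acts freely on this space, and by Borel--Serre \cite{BS} the quotient has the homotopy type of a finite complex. Hence $\cS$ is homotopy equivalent over $\ZZ[K\times H]$ to a bounded complex $P^0$ of finite free modules. On $\cS\otimes_{J\times H}\cA$ we have
\begin{equation}\label{U-def}
U(x\otimes f)=\sum_b xu_b^{-1}\otimes u_bf ,
\end{equation}
and the cohomology with coefficients in $\cA^*$ is computed by the continuous dual of $P^0\otimes_{J\times H}\cA$.

\begin{lemma}[{Liu--Wan--Xiao \cite[Prop.~3.14]{LWX}}]\label{lwx-lemma}
Let $[\,\cdot\,]\colon1+q\ZZ_p\to\ZZ_p\lb T\rb^\times$ be the character sending $\exp q$ to $1+T$. If $a\in1+q\ZZ_p$, $b\in\ZZ_p$, $c\in q\ZZ_p$ and $d\in p\ZZ_p$, then the coefficient of $\binom zm$ in the Mahler expansion of
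$$[a+cz]\binom{(b+dz)/(a+cz)}{n}$$
lies in $(p,T)^{\max(m-\lfloor n/p\rfloor,\,0)}$.
\end{lemma}

Every element of $Ju_b$ has the shape required by this lemma.

\begin{lemma}\label{norm-lemma}
Let $\nn$ be the maximal ideal of $\ZZ_p\lb H\rb$. There is a constant $c<1$ with the following property. For all $\kappa\in\Omega$ we have $|T|,|p/T|,|T'|\le c$, and $M$ has an equivalent norm in which elements of $\ZZ_p\lb H\rb$ have operator norm at most $1$ and elements of $\nn$ have operator norm at most $c$.
\end{lemma}
\begin{proof}
Since $H$ is pro-$p$, there is an $N$ such that $\nn^N$ kills the unit ball of $M$ modulo $p$ for all $\kappa\in\Omega$. Choose $c<1$ that is at least $p^{-1/N}$ and bounds the three functions on $\Omega$. The norm $\sup_{j\ge0}\sup_{\mu\in\nn^j}c^{-j}|\mu x|$ lies between $|x|$ and $p|x|$ and has the required properties.
\end{proof}

Note that $c>1/p$, since $|T|>1/p$.

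\section{A lift of $U$ to a finite complex}\label{sec-chains}

Put $P=P^0\otimes_{\ZZ[K\times H]}\ZZ_p\lb K\times H\rb$. Since $J$ and $J'$ have finite index in $K$, we get the same complex by extending scalars from the group ring of $J\times H$, or of $J'\times H$, to its Iwasawa algebra. From now on tensor products over a compact group are taken over its Iwasawa algebra. In particular $P\otimes_{J\times H}\cA$ is the complex considered above.

Call a continuous $\ZZ_p\lb H\rb$-linear map $\Phi\colon P_i\to P_j$ \emph{semilinear} if
$$\Phi(x\gamma)=\Phi(x)\,\omega\gamma\omega^{-1}\qquad(\gamma\in J').$$
Let $V$ be any $\ZZ_p\lb J\times H\rb$-module with a compatible action of $u_0$. Write $V'$ for $V$ with $\gamma\in J'$ acting as $\omega\gamma\omega^{-1}$. Define
\begin{equation}\label{theta-def}
\theta\colon P_i\otimes_{J\times H}V\to P_i\otimes_{J'\times H}V',\qquad x\otimes f\mapsto\sum_b xk_b^{-1}\otimes u_bf .
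\end{equation}
To see that $\theta$ is well defined, take $\gamma\in J$ and write $u_b\gamma^{-1}=\gamma_bu_{b'}$, where $\gamma_b\in J$ and $b\mapsto b'$ is a permutation. Then $\gamma k_b^{-1}=k_{b'}^{-1}\,\omega^{-1}\gamma_b^{-1}\omega$, and so
$$x\gamma k_b^{-1}\otimes u_bf=xk_{b'}^{-1}\otimes\gamma_b^{-1}u_bf=xk_{b'}^{-1}\otimes u_{b'}\gamma f.$$
A semilinear $\Phi$ induces a map $\Phi\otimes1\colon P_i\otimes_{J'\times H}V'\to P_j\otimes_{J\times H}V$, and we set
$$U_\Phi=(\Phi\otimes1)\circ\theta .$$
The differentials of $P$ are $K$-linear, so they commute with $\theta$. Therefore semilinear chain maps and homotopies of $P$ give chain maps and homotopies of $P\otimes_{J\times H}V$.

\begin{lemma}\label{homotopy-lemma}
Let $R$ be a local ring, not necessarily commutative. Let $C$ and $C'$ be bounded complexes of finite free $R$-modules that have the same rank in each degree. Then every homotopy equivalence $C\to C'$ is homotopic to an isomorphism.
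\end{lemma}
\begin{proof}
If a differential has a unit entry, we can split off a summand $R\xrightarrow{1}R$. Repeating this, write $C=C_{\min}\oplus C_0$ and $C'=C'_{\min}\oplus C'_0$, where the first summands have zero differential modulo the maximal ideal and the second are sums of shifts of $R\xrightarrow{1}R$. The component $C_{\min}\to C'_{\min}$ of the given map is a homotopy equivalence. It is thus bijective modulo the maximal ideal, and so it is an isomorphism.

It follows that $C_0$ and $C_0'$ have the same rank in each degree. These ranks determine the multiplicity of each shift, so $C_0\cong C_0'$. The sum of the two isomorphisms is homotopic to the given map, because maps to or from a contractible complex are null-homotopic.
\end{proof}

\begin{proposition}\label{lift-prop}
There is a semilinear chain map $\Phi\colon P\to P$, independent of the weight and bijective in every degree, such that $U_\Phi$ induces $U$ on cohomology with coefficients in $\cA^*$.
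\end{proposition}
\begin{proof}
Choose homotopy inverse maps $i\colon P^0\to\cS$ and $j\colon\cS\to P^0$ over $\ZZ[K\times H]$, and put $\Phi_0(x)=j(i(x)\omega^{-1})$. This extends to a semilinear homotopy equivalence of $P$. Since $i$ is $K$-linear and $u_b^{-1}=k_b^{-1}\omega^{-1}$, equation \eqref{U-def} gives $jUi=U_{\Phi_0}$.

Conjugation by $\omega$ identifies the local rings $\ZZ_p\lb J'\times H\rb$ and $\ZZ_p\lb J\times H\rb$. Each $P_i$ has the same rank over both, because $[K:J']=[K:J]$. By Lemma \ref{homotopy-lemma}, $\Phi_0$ is homotopic to a bijective semilinear map $\Phi$, and then $U_\Phi$ is homotopic to $U_{\Phi_0}$.
\end{proof}

We can now forget the differentials. Fix a degree $i$, and let $t$ be the rank of $P_i$ over $\ZZ_p\lb J\times H\rb$. A basis identifies $P_i\otimes_{J\times H}V$ with $V^t$. Then $U_\Phi$ is a $t$ by $t$ matrix, independent of $V$, with entries in $\sum_b\ZZ_p\lb J\times H\rb u_b$.

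\section{A determinant at weights of conductor $q^2$}\label{sec-det}

Let $\chi$ be a character of $1+q\ZZ_p$ of order $q$, with values in $\OO=\ZZ_p[\zeta_q]$, and let $k\ge1$. In this section $H$ acts trivially, $\kappa_2=1$, and $\kappa_1(x)=x^{k-1}\chi(x)$ on $1+q\ZZ_p$. Thus $v(T)=1/e$. These data need not come from a point of $\WW$.

Let $V_0$ be the module of $\OO$-valued functions on $\ZZ/q$, with the action \eqref{action} for the character $\chi$. Let $V_1$ be the module of polynomials over $\OO$ of degree less than $k$, with the action \eqref{action} for $x^{k-1}$. The latter extends to all of $M_2(\ZZ_p)$. Multiplication embeds $V=V_0\otimes V_1$ in $A$ as a stable submodule of rank $kq$.

For an injective map between free $\OO$-modules of the same finite rank, define its \emph{mean} to be the valuation of its determinant divided by the rank. Means add under composition and under tensor product.

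\begin{lemma}\label{fourier-lemma}
The map $\theta\colon\ZZ_p\lb K\rb\otimes_JV_0\to\ZZ_p\lb K\rb\otimes_{J'}V_0'$ given by \eqref{theta-def} is injective with mean $1/2$.
\end{lemma}
\begin{proof}
Let $\delta$ and $\xi$ be the indicator functions of $q\ZZ_p$ and $(q/p)\ZZ_p$. The elements $g\otimes\delta$, with $g$ in any set of representatives for $K/K(q)$, form a basis of the source. We have $u_0\delta=\xi$ and $u_b\delta=0$ for $b\ne0$, so $\theta(g\otimes\delta)=gk_0^{-1}\otimes\xi$.

Since $K(q)$ is normal, we may choose the representatives so that $gk_0^{-1}=g'\gamma$, with $g'$ running over $K/J'$ and $\gamma$ over $J'/K(q)$. Then $\theta(g\otimes\delta)=g'\otimes(\omega\gamma\omega^{-1})\xi$. Up to roots of unity, the functions $(\omega\gamma\omega^{-1})\xi$ are
$$z\mapsto\chi(1+qjz)\,\xi(z+l),\qquad 0\le j<p,\quad 0\le l<q/p .$$
For fixed $l$ these are $p$ functions on a set of $p$ points. Their matrix of values becomes $(\zeta_p^{jj'})_{0\le j,j'<p}$ after scaling rows by roots of unity, because $\chi$ has order $p$ on $1+(q^2/p)\ZZ_p$. So $\theta$ is block diagonal with blocks of this form. The determinant of $(\zeta_p^{jj'})$ has square $\pm p^p$.
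\end{proof}

\begin{proposition}\label{det-prop}
The operator $U_\Phi$ on $V^t$ has mean $k/2$.
\end{proposition}
\begin{proof}
The map $\Phi\otimes1$ is an isomorphism of $\OO$-modules, and $P_i$ is free over $\ZZ_p\lb K\times H\rb$. It therefore suffices to find the mean of
$$\theta\colon\ZZ_p\lb K\rb\otimes_JV\to\ZZ_p\lb K\rb\otimes_{J'}V'.$$
Because $u_b=\omega k_b$, this is the composite of
$$g\otimes f_0\otimes f_1\mapsto\sum_b gk_b^{-1}\otimes u_bf_0\otimes k_bf_1$$
with the map induced by the $J'$-linear map $\omega\colon V_1\to V_1'$. Apply the isomorphism $g\otimes f_0\otimes f_1\mapsto(g\otimes f_0)\otimes gf_1$ to the source and target of the first map. It becomes the map of Lemma \ref{fourier-lemma} tensored with the identity of $V_1$, so its mean is $1/2$. The second map has mean $(k-1)/2$, since $\omega z^j=(pz)^{k-1-j}$.
\end{proof}

\section{The matrix of $U$ near the boundary of weight space}\label{sec-matrix}

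Set $h(n)=n-\lfloor n/p\rfloor$. This function is nondecreasing, and $h(n-1)=h(n)$ exactly when $p\mid n$. For $k\ge0$ we have
\begin{equation}\label{h-sum}
h(kq)=ke,\qquad\sum_{n<kq}h(n)=\frac{k^2qe}{2}.
\end{equation}

Let $(U_{m,n})_{m,n\ge0}$ be the matrix of $U_\Phi$ with respect to the functions $\binom zn$. Each $U_{m,n}$ is a $t$ by $t$ matrix over the local ring $B=\ZZ_p\lb T,T'\rb\lb H\rb$, and it acts on $M^t$ once a weight is chosen. Integrating Lemma \ref{lwx-lemma} against the measures on $J\times H$ that occur in $U_\Phi$ gives
\begin{equation}\label{entry-bound}
U_{m,n}\in(p,T)^{\max(m-\lfloor n/p\rfloor,\,0)}M_t(B).
\end{equation}
With respect to the functions $T^n\binom zn$, the matrix of $U_\Phi$ is $\bigl(W_{m,n}T^{h(n)}\bigr)$, where
$$W_{m,n}=T^{\lfloor n/p\rfloor-m}U_{m,n}.$$

\begin{lemma}\label{reduction-lemma}
There are matrices $w_{m,n}\in M_t(\ZZ_p)$, independent of the weight, such that $\|W_{m,n}-w_{m,n}\|\le c$ on $M^t$ for all $\kappa\in\Omega$. For the data of Section \ref{sec-det}, $W_{m,n}$ is congruent to $w_{m,n}$ modulo the maximal ideal of $\OO$.
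\end{lemma}
\begin{proof}
Put $r=m-\lfloor n/p\rfloor$. If $r<0$, take $w_{m,n}=0$. Otherwise \eqref{entry-bound} gives $W_{m,n}=\sum_{j=0}^r(p/T)^jb_j$ with $b_j\in M_t(B)$. Take $w_{m,n}$ congruent to $b_0$ modulo the maximal ideal $(p,T,T',\nn)$, and apply Lemma \ref{norm-lemma}. The second assertion holds because $0<v(T)<1$ in Section \ref{sec-det}.
\end{proof}

For $k\ge0$, let $E_k$ be the block diagonal matrix, indexed by $0\le n\le kq$, whose $n$th block is the identity of size $t$ if $h(n)=ke$ and is zero otherwise. Its rank is at most $2t$. Define
$$Z_k(X)=(w_{m,n})_{0\le m,n\le kq}-XE_k .$$
Every minor of $Z_k(X)$ is a polynomial over $\ZZ_p$ of degree at most $2t$.

\begin{proposition}\label{nonzero-prop}
The polynomial $\det Z_k(X)$ is nonzero modulo $p$.
\end{proposition}
\begin{proof}
For $k=0$ it is a characteristic polynomial. For $k\ge1$ we specialize to the data of Section \ref{sec-det}, for which $U_\Phi$ is a compact operator on $A^t$. Its characteristic power series is a sum of principal minors \cite{Ser}. Hence
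$$\det\bigl(1-X^{-1}T^{-ke}U_\Phi\bigr)=\sum_S(-X)^{-|S|}\det(W_S)\prod_{(n,j)\in S}T^{h(n)-ke},$$
where $S$ runs over the finite subsets of $\ZZ_{\ge0}\times\{1,\dots,t\}$ and $W_S$ is the corresponding principal submatrix. By \eqref{h-sum}, the least exponent of $T$ that occurs is
$$\mu=t\sum_{n<kq}\bigl(h(n)-ke\bigr)=-\frac{tk^2qe}{2}.$$
It occurs exactly when $S$ contains all indices with $h(n)<ke$ and none with $h(n)>ke$. So $T^{-\mu}$ times the series has coefficients in $\OO$, and by Lemma \ref{reduction-lemma} it is congruent to $(-X)^{-t(kq+1)}\det Z_k(X)$ modulo the maximal ideal.

It remains to show that the Gauss norm of the series is at least $|T|^\mu$. The series is the product of the corresponding polynomial for the stable submodule $V^t$ and an entire series in $X^{-1}$ with constant term $1$. The second factor has Gauss norm at least $1$. By Proposition \ref{det-prop}, the top coefficient of the first has valuation
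$$tkq\Bigl(\frac k2-k\Bigr)=-\frac{tk^2q}{2}=\mu\,v(T).$$
Since the Gauss norm is multiplicative, the result follows.
\end{proof}

\section{The spectrum of $U$ near the boundary of weight space}\label{sec-spectrum}

We return to a weight $\kappa\in\Omega$. If there is more than one prime above $p$, then $M$ is infinite-dimensional and $U_\Phi$ is not compact. So in place of a Newton polygon we estimate a resolvent. Extend scalars to contain a given nonzero algebraic $p$-adic number $a$.

For $0<\varepsilon\le1$, let $\mathcal B_\varepsilon$ be the Banach space of functions $\sum_n x_n\binom zn$ with $x_n\in M^t$ and $|x_n|\,|T|^{-\varepsilon n}$ bounded.

\begin{lemma}\label{radius-lemma}
If $U_\Phi-a$ is bijective on $\mathcal B_1$, then it is bijective on $\cA^t$.
\end{lemma}
\begin{proof}
For all $m$ and $n$ we have $\max(m-n/p,0)+\varepsilon n\ge\min(p\varepsilon,1)\,m$. So \eqref{entry-bound} shows that $U_\Phi$ maps $\mathcal B_\varepsilon$ into $\mathcal B_{\min(p\varepsilon,1)}$. By Amice's theorem \cite{Ami}, the functions $\lfloor n/p^s\rfloor!\binom zn$ form an orthonormal basis of $A$. As $s$ is large, this gives $\mathcal B_1\subseteq\cA^t\subseteq\mathcal B_\varepsilon$ for some $\varepsilon>0$. Thus $U_\Phi$ is nilpotent on $\cA^t/\mathcal B_1$, and $U_\Phi-a$ is bijective on this quotient.
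\end{proof}

\begin{proposition}\label{gap-prop}
Let $k\ge0$ be an integer, and suppose that
$$0<\bigl|v(a)-ke\,v(T)\bigr|<\frac{\log_p(1/c)}{4t+1},$$
where $\log_p$ is the real logarithm to base $p$. Then $U_\Phi-a$ is bijective on $\cA^t$.
\end{proposition}
\begin{proof}
Write $a=T^{ke}y$ and $\rho=\max(|y|,|y|^{-1})$. The hypothesis says that $\rho>1$ and $c\rho^{4t+1}<1$. In particular $\rho^{4t}<p$.

By Proposition \ref{nonzero-prop}, some coefficient of $\det Z_k(X)$ is a unit. At $X=y$ the terms with unit coefficients have distinct absolute values, each at least $\rho^{-2t}$. The other terms have absolute value at most $\rho^{2t}/p<\rho^{-2t}$. So $|\det Z_k(y)|\ge\rho^{-2t}$, and Cramer's rule gives $\|Z_k(y)^{-1}\|\le\rho^{4t}$.

Use the functions $T^n\binom zn$ to identify $\mathcal B_1$ with the bounded sequences in $M^t$. Divide the $n$th column of $U_\Phi-a$ by $T^{h(n)}$ if $n\le kq$, and by $a$ if $n>kq$. This does not affect bijectivity. The resulting operator $L$ has entries
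$$L_{m,n}=\begin{cases}W_{m,n}-yT^{ke-h(n)}\delta_{m,n}&\text{if }n\le kq,\\ y^{-1}T^{h(n)-ke}W_{m,n}-\delta_{m,n}&\text{if }n>kq.\end{cases}$$
Note that $h(n)>ke$ when $n>kq$. By Lemma \ref{reduction-lemma} and the bound $|T|\le c$, we have $\|L-L_0\|\le c\rho$, where
$$L_0=\begin{pmatrix}Z_k(y)&0\\(w_{m,n})_{m>kq\ge n}&-1\end{pmatrix}.$$
The operator $L_0$ is invertible with $\|L_0^{-1}\|\le\rho^{4t}$. Since $c\rho^{4t+1}<1$, a geometric series inverts $L$. Now apply Lemma \ref{radius-lemma}.
\end{proof}

The width of the gap is independent of $k$ and of $\kappa\in\Omega$. We can now prove the first theorem.

\setcounter{theoremmain}{0}
\begin{theoremmain}
Suppose that $F_\pp=\QQ_p$. Over the region $1/p<|w_\pp|<1$, the eigenvariety is the disjoint union of open and closed subspaces $\XX_{\pp,I}$, for $I\in\mathcal I$, such that
$$\frac{v(a_\pp)}{e\,v(w_\pp)}\in I\quad\text{on }\XX_{\pp,I}.$$
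If $p$ splits completely in $F$, then each intersection $\bigcap_{\pp\mid p}\XX_{\pp,I_\pp}$ is finite over the region of $\WW$ where $|w_\pp|>1/p$ for all $\pp\mid p$.
\end{theoremmain}
\begin{proof}
Let $\eta>0$ be the least of the bounds in Proposition \ref{gap-prop} as the degree $i$ varies. If $0<|v(a)-ke\,v(T)|<\eta$, then $U_\Phi-a$ is an automorphism of the complex of Banach spaces $P\otimes_{J\times H}\cA$, and hence of its continuous dual. By Proposition \ref{lift-prop}, $a$ is then not an eigenvalue of $U$ on cohomology in any degree.

By Proposition \ref{hansen-prop}, it follows that over $\Omega$ the valuation of the invertible function $a_\pp/w_\pp^{ke}$ on $\XX$ is everywhere either $0$, at least $\eta$, or at most $-\eta$. On an affinoid of $\XX$ over $\Omega$, these conditions define three disjoint affinoid subdomains that cover it, and only finitely many $k$ are relevant. As $\Omega$ was arbitrary, the loci $\XX_{\pp,I}$ form an admissible cover by disjoint open subspaces.

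Now suppose that $p$ splits completely, and let $\Omega$ be an affinoid on which all $|w_\pp|>1/p$. The part of $\bigcap_\pp\XX_{\pp,I_\pp}$ over $\Omega$ is open and closed in the part of $\XX$ over $\Omega$. By Proposition \ref{hansen-prop} it is finite over $\Omega\times\Aff^1$. The function $a_p^{-1}$ is bounded on it, so its image is closed in $\Omega\times\mathbb P^1$ and misses infinity. It is therefore proper over $\Omega$ with finite fibers, hence finite.
\end{proof}

\section{Families near the boundary of weight space}\label{sec-families}

In this section $p$ splits completely in $F$. A component of $\XX$ may have smaller dimension than $\WW$, so it is not obvious that it approaches the boundary while staying in a single piece. We show this using a maximum principle.

\begin{theoremmain}
Let $Y\subseteq\XX$ be an irreducible closed subspace of positive dimension on which the central character of the weight is constant. Then there are $\pp\mid p$ and $I\in\mathcal I$ such that $Y\cap\XX_{\pp,I}$ contains a sequence of points with $|w_\pp|\to1$. Along this sequence $v(a_\pp)\to0$.
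\end{theoremmain}
\begin{proof}
Let $\mathbb D$ be the open unit polydisc with coordinates $w_\pp$. The space of weights with a given central character is finite over $\mathbb D$. So the functions $w_\pp$ and $a_p^{-1}$ define a finite morphism $Y\to\mathbb D\times\Aff^1$.

Let $\Sigma$ be a maximal set of primes above $p$, possibly empty, such that $\sum_{\pp\in\Sigma}v(w_\pp)<1$ at some point of $Y$. Choose a rational number $\tau<1$ and a positive integer $N$ such that the function
$$f=a_p\prod_{\pp\in\Sigma}w_\pp^N$$
satisfies $v(f)<N\tau$ at that point. Let $\mathcal Z\subset\Aff^1$ be the connected open subspace $v(z)<N\tau$, and let $Y_0$ be a connected component of $f^{-1}(\mathcal Z)$. On $Y_0$ we have
$$v(a_p)<N\tau\qquad\text{and}\qquad\sum_{\pp\in\Sigma}v(w_\pp)<\tau .$$

The morphism $Y_0\to\mathbb D\times\Aff^1\times\mathcal Z$ is finite. Suppose that every $|w_\pp|$ were bounded away from $1$ on $Y_0$. Then, as at the end of the previous proof, $f\colon Y_0\to\mathcal Z$ would be finite. Since $Y_0$ has positive dimension, it would be surjective. This is impossible because $v(f)\ge0$.

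So there are a prime $\pp$ and a sequence in $Y_0$ along which $v(w_\pp)\to0$. We must have $\pp\in\Sigma$, since otherwise $\Sigma\cup\{\pp\}$ would contradict maximality. Thus $|w_\pp|>1/p$ on all of $Y_0$. As $Y_0$ is connected, Theorem \ref{thm-halo} places it in a single $\XX_{\pp,I}$.
\end{proof}

In parallel weight we can say more. Let $\Delta$ be a connected component of the space of weights $(\psi\circ\mathrm{N}_{F/\QQ},1)$, where $\psi$ is a character of $\ZZ_p^\times$. It is an open unit disc on which every $w_\pp$ equals the same coordinate $T$. Part (3) below answers, for these families, a question that Coleman and Mazur \cite{CM} asked about the eigencurve.

\begin{corollary}\label{parallel-cor}
Let $Y\subseteq\XX$ be an irreducible closed curve lying over $\Delta$.
\begin{enumerate}
\item Over the annulus $1/p<|T|<1$, the curve $Y$ is a nonempty disjoint union of curves, each finite and surjective over the annulus. On each of them, for $|T|$ close enough to $1$, the ratios $v(a_\pp)/v(T)$ in a fiber are independent of $T$.
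\item $Y$ contains classical points of parallel weight $2$.
\item If $Y$ is finite over $\Delta$, then it is ordinary.
\end{enumerate}
\end{corollary}
\begin{proof}
\begin{enumerate}
\item The image of $Y$ in $\Delta\times\Aff^1$ is an irreducible component of a Fredholm hypersurface. It is therefore itself a Fredholm hypersurface \cite[\S4]{Con}, so its image in $\Delta$ is Zariski open and meets the annulus. By Theorem \ref{thm-halo} the pieces of $Y$ are finite over the annulus. Being curves, the nonempty ones are surjective.

The normalization of a piece is finite and flat over the annulus, and the characteristic polynomial of $a_\pp$ has bounded coefficients defined over $\QQ_p$. For $|T|$ near $1$, each nonzero coefficient has valuation $\alpha+\beta v(T)$, for fixed integers $\alpha\ge0$ and $\beta$. The slopes are $O(v(T))$, so only coefficients with $\alpha=0$ can give vertices of the Newton polygon.

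\item Fix a piece, and take a point of it at which $\psi$ has large finite order. All slopes at this point are close to $0$, so it is classical by the control theorem \cite[Thm.~3.2.5]{Han}.

\item The norm of $a_p$ from the normalization of $Y$ is a function without zeros on an open disc, so its valuation is constant. By (1) the constant is $0$. Since slopes are nonnegative, they all vanish.
\end{enumerate}
\end{proof}

Finally, we check that the decomposition is infinite in the first case with a complex place, and that the two indices vary independently.

\begin{proposition}
Let $F$ be imaginary quadratic with $p=\pp\bar\pp$, and let $D=M_2(F)$. For a suitable tame level, $\XX_{\pp,(j,j+1)}\cap\XX_{\bar\pp,(j',j'+1)}$ is nonempty for all $j,j'\ge0$.
\end{proposition}
\begin{proof}
Put $k=j+j'+1$. For a definite quaternion algebra over $\QQ$ and a fixed neat tame level, the piece of the eigencurve indexed by $(j,j+1)$ has positive degree over the boundary annuli \cite[Thm.~1.3]{LWX}. By classicality and the Jacquet--Langlands correspondence, there is thus a newform of weight $k+1$, with character of conductor $q^2$ at $p$, whose slope $\sigma$ lies in $(j,j+1)$. Its tame level is bounded independently of $j$ and $j'$. It does not have complex multiplication by $F$, since that would force $\sigma\in\{0,k\}$. So its base change to $F$ is cuspidal.

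At each prime above $p$ the base change has two refinements, of slopes $\sigma$ and $k-\sigma\in(j',j'+1)$. Choose the first at $\pp$ and the second at $\bar\pp$. Each slope is less than $k$, so the control theorem, applied one prime at a time \cite{BW}, gives a point of $\XX$. At this point $v(w_\pp)=v(w_{\bar\pp})=1/e$.
\end{proof}

\section{Other Work}\label{sec-other}

For $F=\QQ$ and $D$ definite, Theorem \ref{thm-halo} is due to Liu, Wan and Xiao \cite{LWX}. They also find the degrees of the pieces and show that, closer to the boundary, the slopes form finitely many arithmetic progressions. Diao and Yao \cite{DY} treat the Coleman--Mazur eigencurve itself. For totally real $F$ in which $p$ splits completely and $D$ totally definite, the theorem is due to Ren and Zhao \cite{RZ} for odd $p$, and Johansson and Newton \cite{JN} study the case where one weight varies at a time. I know of no earlier result of this kind for a field with a complex place. For definite unitary groups of higher rank, Ye \cite{Ye} gives upper and lower bounds for the Newton polygon.

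In the situation of \cite{Roe}, the pieces indexed by open intervals are empty and each remaining piece is an annulus. In making this comparison one should read the slopes there as $0,2v,4v,\ldots$. Indeed, the proof of \cite[Prop.~7.4]{Roe} takes $d^3=w_0^2$, and so gives $|b_\alpha|=|w_0|^{\alpha(\alpha-1)}$. This matches the value $e=2$ for $p=3$.

Over $\QQ$, exact slopes at all weights are given by the ghost theorem of Liu, Truong, Xiao and Zhao \cite{LTXZ}, when $p\ge11$ and the residual representation is reducible and very generic at $p$. Wang \cite{Wang} treats non-generic cases. Like the present paper, these works exploit modules that are projective over $\ZZ_p\lb\GL_2(\ZZ_p)\rb$. They work with a single module on which $\GL_2(\QQ_p)$ acts, whereas Proposition \ref{lift-prop} needs only a complex and an action up to homotopy.

\end{document}
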